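# Periodic rays land in the Eremenko–Lyubich class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic ray of a transcendental entire function with bounded singular set lands at a repelling or parabolic periodic point. No assumption is made on the singular orbits, the number of singular values, or the order of growth. Without assumptions on the singular orbits, this was previously known only for exponential maps, and it was open for cosine maps.

## 1. Introduction

For an entire function $f$, let $S(f)$ be the closure of the set of critical and finite asymptotic values. The class $\mathcal B$ consists of the transcendental entire functions with $S(f)$ bounded. A *periodic ray*, or periodic hair [BR], is a continuous injective map $\gamma:\mathbb R\to\mathbb C$ such that, for some $p\ge1$,
$$f^p(\gamma(t))=\gamma(t+1)\ \text{ for all }t,\qquad \gamma(t)\to\infty\ \text{ as }t\to+\infty. \tag{1}$$
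It *lands* at $z_0$ if $\gamma(t)\to z_0$ as $t\to-\infty$. A ray may pass through critical points.

**Theorem 1.** *Every periodic ray of every $f\in\mathcal B$ lands at a repelling or parabolic periodic point in $\mathbb C$.*

### Previous results

For polynomials with connected Julia set, the landing of periodic rays is a theorem of Douady and Hubbard [Mi, Theorem 18.10]. For transcendental maps the following was known.

* Schleicher and Zimmer [SZ] treated exponential maps under conditions on the singular orbit. Rempe [R1] then settled the whole exponential family, by an argument that needs a one-dimensional parameter space.
* In class $\mathcal B$, periodic rays land if the postsingular set is bounded ([R2]; see also [De, BR]). Rempe [R2] also proved landing under conditions on the particular ray, for instance if $S(f)$ lies in the Julia set and the ray does not accumulate on $S(f)$.
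* Pardo-Simón [P1, P2] proved landing for classes of *strongly postcritically separated* maps, whose critical values may escape.

Benini and Fagella [BF2, §1] state the expectation that a periodic ray lands unless its forward orbit contains a singular value. Benini and Rempe [BR, §13] record that the problem is open already for cosine maps $ae^z+be^{-z}$. Theorem 1 settles both questions.

### Consequences

A *periodic tail* is a continuous injective map $\gamma:[0,\infty)\to\mathbb C$ satisfying (1). It is continued to negative parameters by taking preimages.

**Corollary 2.** *Continue a periodic tail of $f\in\mathcal B$ backwards, making arbitrary choices at critical points. Either the continuation lands at a repelling or parabolic periodic point, or it breaks off at a finite parameter and contains a point of the forward orbit of an asymptotic value. In particular, it lands if no asymptotic value escapes, and hence for every cosine map.*

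We can also remove the landing hypothesis from theorems of Benini and Fagella.

**Corollary 3.** *Let $f$ be a finite composition of finite-order functions in $\mathcal B$, and suppose that no singular value of $f$ escapes.*

1. *For each $p$, the rays fixed by $f^p$ and their landing points divide the plane into finitely many regions. Each region contains exactly one of the following: a fixed point of $f^p$ at which none of these rays lands, or an $f^p$-invariant immediate parabolic basin.*
2. *No Cremer periodic point lies on the boundary of a periodic Fatou component.*
3. *If $f$ has $q<\infty$ singular values, then all but at most $q$ repelling cycles consist of landing points of periodic rays.*

### Method

Our use of the two sides of a ray parallels Pardo-Simón's treatment of cosine maps [P1]. She replaces each ray by two signed copies, pulls these back separately through critical points, and confines each copy using preimages of curves from the critical values to infinity. Such partitions appear earlier in [SZ], and Rempe [R3] remarks that accessibility of the singular values yields landing.

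In general no such curves are available. We construct them from the ray itself. We try to pull back a one-sided neighbourhood of the ray indefinitely. The first failure produces a curve to infinity, called a *cut*, which the ray can never cross. A cut makes certain pullbacks pairwise disjoint. A length–area argument, as in the proof of Gross's star theorem, then controls them.

## 2. Preliminaries

Since $f^p\in\mathcal B$, we assume $p=1$. Write $\Gamma=\gamma(\mathbb R)$ and $\Gamma_t=\gamma([t,\infty))$. An *arc* is an injective path. A *line* is a subset of $\mathbb C$ whose union with $\infty$ is a Jordan curve in the sphere.

### 2.1. Quoted results

**(A)** [EL, Lemma 1 and Theorem 1] If $f\in\mathcal B$, then $|zf'(z)/f(z)|\to\infty$ as $|f(z)|\to\infty$, and all escaping points lie in the Julia set $J(f)$. In particular $\Gamma\subset J(f)$.

**(B)** [Ba] Repelling periodic points are dense in $J(f)$.

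**(C)** (Snail Lemma [Mi, Lemma 16.2]) Let $g$ be holomorphic near a fixed point $z_0$. If a path $\alpha:[0,\infty)\to\mathbb C\setminus\{z_0\}$ converges to $z_0$ and satisfies $g(\alpha(u))=\alpha(u+1)$, then $|g'(z_0)|<1$ or $g'(z_0)=1$.

**(D)** (Darboux–Picard) An entire function that is injective on a Jordan curve in $\mathbb C$ maps the closed inside of the curve homeomorphically onto the closed inside of its image.

Using (A), fix a disc $D=\{|z|<r\}$ containing $S(f)$, $f(0)$ and $\gamma(0)$, such that
$$|zf'(z)/f(z)|\ge2\quad\text{whenever }|f(z)|>r. \tag{2}$$

### 2.2. Lifts and inverse branches

Let $g$ be an iterate of $f$, and let $\alpha$ be an arc.

**(L1)** *A lift under $g$ of an initial segment of $\alpha$ can be continued until it covers all of $\alpha$ or tends to $\infty$. The continuation is unique until it meets a critical point, where there are at least two choices.*

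Indeed, the limit set of a lift defined on $[0,u)$ is connected and lies in the countable set $g^{-1}(\alpha(u))\cup\{\infty\}$. So it is a single point. If that point is finite, the local normal form $z\mapsto z^d$ continues the lift. In particular, every maximal lift of an arc to $\infty$ is an arc to $\infty$.

**(L2)** *Two lifts of $\alpha$ that start at the same point and separate immediately never meet again.*

Otherwise they would bound a bounded Jordan domain $U$. Then $g(U)$ would be a nonempty bounded open set whose boundary lies in a compact arc, which is impossible.

A *branch* of $g^{-1}$ on a set $H$ is a continuous map $h:H\to\mathbb C$ with $g\circ h=\mathrm{id}$. It is injective. It is also holomorphic in the interior of $H$, by the removable singularity theorem.

**(L3)** *If the interior of $H$ is connected and dense in $H$, then two branches on $H$ that agree along an arc are equal.*

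The arc contains a point that is not a critical value of $g$. Near that point both branches equal the same local inverse, and the identity theorem applies.

### 2.3. The two sides of the ray

By the Schoenflies theorem, for each $T$ there is an orientation-preserving homeomorphism $\chi$ of $\mathbb C$ with $\chi(t)=\gamma(t)$ for all $t\ge T$. We call $\chi$ a *chart*.

Let $\varepsilon\in\{+1,-1\}$ and $t>T$. A path *leaves $\gamma(t)$ on side $\varepsilon$* if it starts at $\gamma(t)$ and an initial segment, minus the starting point, lies in $\chi(\{\varepsilon\operatorname{Im}z>0\})$. This does not depend on the chart. If $\gamma(t)$ is not critical, then $f$ maps each side at $\gamma(t)$ to the same side at $\gamma(t+1)$.

An *$\varepsilon$-collar over $[a,b]$* is a set
$$H=\chi(\{s+i\varepsilon y: a\le s\le b,\ 0\le y\le\eta\}),\qquad T<a<b,\quad \eta>0.$$
Its *base* is $\gamma([a,b])$. A collar is allowed to meet $\gamma((-\infty,T))$, since we do not assume that $\gamma$ is an embedding.

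We use two consequences of the Jordan curve theorem.

**(P1)** *Let $\beta$ be an arc to $\infty$ that leaves $\gamma(t)$ on side $\varepsilon$ and meets $\Gamma_t$ only at $\gamma(t)$. One complementary component $R$ of the line $\Gamma_t\cup\beta$ coincides with side $\varepsilon$ near every $\gamma(s)$ with $s>t$. The other component $L$ contains $\gamma((t-\delta,t))$ for small $\delta>0$.*

**(P2)** *Suppose a Jordan curve in the sphere meets $\Gamma$ exactly in $\gamma([s,s'])$, where $s<s'$, and leaves the two ends of this arc on opposite sides. Then it separates $\gamma((-\infty,s))$ from $\gamma((s',\infty))$.*

To verify these, work in a chart. The two sides of the shared real interval lie in different complementary components. At an endpoint where the curve leaves on side $\varepsilon$, a small half-disc joins side $-\varepsilon$ of the interval to the continuation of the real axis.

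**Definition.** A *backward system* on a collar $H$ over $[a,b]$ is a sequence of branches $h_n$ of $f^{-n}$ on $H$ such that
$$h_n(\gamma(s))=\gamma(s-n)\qquad(a\le s\le b,\ n\ge0).$$
Side $\varepsilon$ is *good* if there is $T_\varepsilon$ such that, for every $[a,b]\subset(-\infty,T_\varepsilon)$, some $\varepsilon$-collar over $[a,b]$ carries a backward system.

By (L3), a backward system satisfies $f\circ h_{n+1}=h_n$. The set $\Gamma_{b+1}$ is forward invariant and disjoint from $H$, so every $h_n$ omits it. By Montel's theorem, $(h_n)$ is normal in the interior of $H$.

Most of the proof consists of showing that both sides are good.

## 3. A side that is not good has a cut

**Definition.** An *$\varepsilon$-cut at $t_0$* consists of sets $\beta$ and $\sigma$ with the following properties.

* $\beta$ is an arc to $\infty$ that leaves $\gamma(t_0)$ on side $\varepsilon$ and meets $\Gamma_{t_0}$ only there. We write $\Lambda=\Gamma_{t_0}\cup\beta$.
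* $\sigma$ is either the single point $\gamma(t_0+1)$, or a compact arc that leaves $\gamma(t_0+1)$ on side $\varepsilon$ and is otherwise disjoint from $\Lambda$.
* $f(\beta)\subset\sigma\cup\Gamma_{t_0+1}$.

**Lemma 4.** *If there is no $\varepsilon$-cut, then side $\varepsilon$ is good.*

*Proof.* **Step 1: one-sided injectivity.** We show that near every $\gamma(t)$, the map $f$ sends the closed side $\varepsilon$ homeomorphically onto the closed side $\varepsilon$ near $\gamma(t+1)$.

Take a small chart disc $\Delta$ centred at $\gamma(t+1)$. Let $\Delta'$ be the component of $f^{-1}(\Delta)$ containing $\gamma(t)$. The map $f:\Delta'\to\Delta$ is topologically $z\mapsto z^d$.

The real diameter of $\Delta$ consists of a forward radius, contained in $\Gamma_{t+1}$, and a backward radius. Their $2d$ lifts alternate around $\gamma(t)$. They divide $\Delta'$ into sectors, each mapped homeomorphically onto a half-disc. The ray passes through $\gamma(t)$ along one lift of each type.

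If side $\varepsilon$ is a single sector, the assertion holds. Otherwise, side $\varepsilon$ contains another lift of the forward radius. Extend it to a maximal lift $\beta$ of $\Gamma_{t+1}$. By (L1) and (L2), $\beta$ is an arc to $\infty$ that meets $\Gamma_t$ only at $\gamma(t)$. With $\sigma=\{\gamma(t+1)\}$, this is an $\varepsilon$-cut, contrary to assumption.

**Step 2: choice of collar.** Given $[a,b]$, take a chart with $T<a$. Let $H$ be the $\varepsilon$-collar formed by the arcs
$$\sigma_s=\chi(s+i\varepsilon[0,\eta]),\qquad a\le s\le b.$$
For small $\eta$, Step 1 and compactness show that $f$ maps $H$ minus its base into $\chi(\{\varepsilon\operatorname{Im}z>0\})$. Since $\gamma(s+1)\ne\gamma(s)$, we can also arrange that $f(\sigma_s)\cap\sigma_s=\emptyset$ for all $s\in[a,b]$. Thus
$$f\big(\sigma_s\setminus\{\gamma(s)\}\big)\cap(\sigma_s\cup\Gamma_s)=\emptyset. \tag{3}$$

**Step 3: lifting the arcs.** We claim that, for all $s\in[a,b]$ and $n\geq 0$, the whole arc $\sigma_s$ has a lift $\sigma_{s,n}$ under $f^n$ that leaves $\gamma(s-n)$ on side $\varepsilon$ and meets no critical point of $f^n$ after its starting point.

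This is trivial for $n=0$. Assume it for $n$, and put $\sigma=\sigma_{s,n}$ and $t_0=s-n-1$. Since $\sigma_s\cap\Gamma_s=\{\gamma(s)\}$, the set $A=\sigma\cup\Gamma_{t_0+1}$ is an arc to $\infty$.

By Step 1, we can begin to lift $\sigma$ under $f$, leaving $\gamma(t_0)$ on side $\varepsilon$. If the claim fails for $n+1$, then by (L1) one of the following happens.

* The lift tends to $\infty$. In this case call it $\beta$.
* The lift reaches a first critical point $c\neq\gamma(t_0)$ of $f$. Let $\beta_1$ be the lift up to $c$, and let $A'$ be the subarc of $A$ from $f(c)$ to $\infty$. Then $\beta_1\cup\Gamma_{t_0}$ is a lift of $A'$ starting at $c$. Since $c$ is critical, there is a second maximal lift $\beta_2$ of $A'$ from $c$ that separates from the first immediately. By (L1) and (L2), it tends to $\infty$ and meets the first lift only at $c$. Put $\beta=\beta_1\cup\beta_2$.

In both cases $\beta$ is an arc to $\infty$ that leaves $\gamma(t_0)$ on side $\varepsilon$, meets $\Gamma_{t_0}$ only there, and satisfies $f(\beta)\subset A$. For $\Lambda=\Gamma_{t_0}\cup\beta$ we therefore have
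$$f^{n+1}(\Lambda)\subset\sigma_s\cup\Gamma_s,\qquad f^{n+1}\big(\sigma\setminus\{\gamma(t_0+1)\}\big)=f\big(\sigma_s\setminus\{\gamma(s)\}\big).$$
By (3), $\sigma$ meets $\Lambda$ only at its starting point. We have constructed an $\varepsilon$-cut, a contradiction. This proves the claim.

**Step 4.** Define $h_n$ on $H$ by mapping each $\sigma_s$ to its lift $\sigma_{s,n}$. Near the base, $h_n$ is a composition of the one-sided inverses from Step 1, so it is continuous there. Along the rest of each lift, $f^n$ is a local homeomorphism, so the lifts depend continuously on $s$. Hence $(h_n)$ is a backward system. ∎

## 4. Consequences of a cut

Fix an $\varepsilon$-cut at $t_0$, and let $R$ and $L$ be the components of $\mathbb C\setminus\Lambda$ given by (P1). Then $\sigma\setminus\{\gamma(t_0+1)\}\subset R$, and so
$$f(\Lambda)\subset\sigma\cup\Gamma_{t_0+1}\subset\mathbb C\setminus L. \tag{4}$$

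**Lemma 5.** $\gamma((-\infty,t_0))\subset L$.

*Proof.* Otherwise, by (P1), there is a largest $s<t_0$ with $\gamma(s)\in\Lambda$. Injectivity gives $\gamma(s+1)\notin\Gamma_{t_0+1}$, so (4) gives $\gamma(s+1)\in R$. But
$$\gamma(s+1)\in\gamma((s,t_0))\cup\Gamma_{t_0}\subset L\cup\Lambda,$$
a contradiction. ∎

**Lemma 6.** *For a dense set of $t\in(t_0,t_0+1)$ there are arcs $\ell_n:[0,\infty)\to\mathbb C$ to $\infty$, for $n\ge0$, such that:*

1. *$\ell_n$ leaves $\gamma(t-n)$ on side $\varepsilon$ and is otherwise disjoint from $\Gamma$;*
2. *the $\ell_n$ are pairwise disjoint, and $f\circ\ell_{n+1}=\ell_n$;*
3. *for each fixed $u$, the spherical diameter of $\ell_n([0,u])$ tends to $0$.*

We call these arcs *legs at $t$*.

*Proof.* The domain $G=R\setminus\sigma$ is a Jordan domain in the sphere with at most one slit. By Lemma 5 it is disjoint from $\Gamma$. By Carathéodory's theorem, there is a conformal map $\varphi$ from the upper half-plane onto $G$ that extends continuously to the boundary, satisfies $\varphi(\infty)=\infty$, and maps a real interval $X$ homeomorphically onto $\gamma((t_0,t_0+1))$. For $x\in X$, write
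$$\varphi(x)=\gamma(t(x)),\qquad \ell_0^x(u)=\varphi(x+iu).$$

For each $n$, omit the finitely many $x$ for which $\gamma(t(x)-n)$ is a critical point of $f^n$. For the other $x$, let $\ell_n^x$ be the lift of $\ell_0^x$ under $f^n$ starting at $\gamma(t(x)-n)$. We define it on the maximal interval $[0,U_n(x))$ on which it exists and avoids critical points of $f^n$. Then $f\circ\ell_{n+1}^x=\ell_n^x$ wherever the left side is defined.

The set $\Omega_n$ of the corresponding points $x+iu$ with $0<u<U_n(x)$ is open. The map $\psi_n(x+iu)=\ell_n^x(u)$ is holomorphic on $\Omega_n$. It is injective because $f^n\circ\psi_n=\varphi$.

*Disjointness.* The arc $\ell_0^x$ avoids $\sigma\cup\Gamma_{t_0+1}$, so by (4) the arc $\ell_1^x$ avoids $\Lambda$. It starts in $L$ by Lemma 5, and hence stays in $L$. Since $L$ is disjoint from $f(\Lambda)$, induction gives $\ell_n^x\subset L$ for all $n\ge1$.

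It follows that the sets $\psi_n(\Omega_n)$ are pairwise disjoint. Indeed, if $m<n$, then $f^m$ maps $\psi_m(\Omega_m)$ into $G$ and $\psi_n(\Omega_n)$ into $L$.

*Length and area.* Consider the metric $\lambda(z)|dz|$, where
$$\lambda(z)=\frac1{(2+|z|)\log(2+|z|)}.$$
It is complete on $\mathbb C$, has finite area, and dominates a constant multiple of the spherical metric. Put
$$E_n(x)=\int_0^{U_n(x)}\lambda(\psi_n(x+iu))^2\,|\psi_n'(x+iu)|^2\,du.$$
By injectivity and disjointness,
$$\int_X\sum_n E_n(x)\,dx\le\iint_{\mathbb C}\lambda^2<\infty.$$
Thus $\sum_nE_n(x)<\infty$ for almost every $x$. Among these, discard the countably many $x$ for which $\ell_0^x$ contains a critical value of some iterate of $f$. The remaining $x$ are dense in $X$. Fix one.

By Cauchy–Schwarz, the $\lambda$-length of $\ell_n^x$ on $[0,\min(u,U_n(x)))$ is at most $\sqrt{uE_n(x)}$. If $U_n(x)$ were finite, completeness would make the lift converge to a finite point. That point is not critical for $f^n$, so the lift could be continued. Hence $U_n(x)=\infty$ for every $n$.

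Take $t=t(x)$ and $\ell_n=\ell_n^x$. Property 3 follows from $E_n(x)\to0$. Property 1 holds because $f^n$ preserves sides at the noncritical point $\gamma(t-n)$ and maps $\ell_n((0,\infty))$ into $G$, which misses the invariant set $\Gamma$. Property 2 follows from property 1 and the disjointness proved above. ∎

**Lemma 7.** *Let $(\ell_n)$ be legs at $t$ on side $\varepsilon$. Then side $\varepsilon$ is good, or $\min_u|\ell_n(u)|\to\infty$ as $n\to\infty$.*

*Proof.* Let $T_0$ be the largest parameter with $|\gamma(T_0)|=r$, and put
$$W=\{|z|>r\}\setminus\Gamma_{T_0}.$$
This domain is simply connected and contains no singular values. So each component of $f^{-1}(W)$, called a *fundamental domain*, is mapped conformally onto $W$. Fundamental domains are disjoint from $\Gamma_{T_0}$.

A compact set meets only finitely many fundamental domains. Indeed, every point has arbitrarily small disc neighbourhoods whose intersection with $W$ has at most two components, and $f$ is locally a finite branched covering.

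A final segment of each leg lies in $W$. Hence, for $n\ge1$, a final segment of $\ell_n$ lies in some fundamental domain $F_n$.

**Case 1: each fundamental domain occurs only finitely often in $(F_n)$.** Then $F_n$ eventually avoids any given compact set. Choose $n_0$ such that $F_n\cap\overline D=\emptyset$ for $n\ge n_0$. Choose $u>0$ with $\ell_{n_0}([u,\infty))\subset F_{n_0}$.

If $n\geq n_0$ and $\ell_n([u,\infty))\subset F_n$, then this set avoids $\overline D\cup\Gamma$ and so lies in $W$. Its lift $\ell_{n+1}([u,\infty))$ then lies in a single fundamental domain, which must be $F_{n+1}$. By induction, $\ell_n([u,\infty))\subset F_n$ for all $n\ge n_0$. With Lemma 6(3), this gives $\min|\ell_n|\to\infty$.

**Case 2: some fundamental domain $F$ occurs infinitely often.** We first show that $F_k=F_m=F$ and $k<j<m$ imply $F_j=F$.

Using arcs of large circles in a chart, we can join $\ell_{k-1}$ to $\ell_{m-1}$ within $W$, outside any prescribed compact set. Lifting to $F$ gives paths in $F$ from $\ell_k$ to $\ell_m$, again outside any prescribed compact set. By (P1), these paths must cross the line $\Gamma_{t-j}\cup\ell_j$. Far out, $F$ is disjoint from $\Gamma_{t-j}$. So $\ell_j$ meets $F$ arbitrarily far out, and $F_j=F$.

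Thus there is $n_0$ with $F_n=F$ for all $n\ge n_0$.

Let $R_n$ be the domain $R$ that (P1) associates to $\ell_n$. It is disjoint from $\Gamma$. The arc $\ell_n$ divides $R_{n+1}$ into $R_n$ and a second Jordan domain, whose closure in $\mathbb C$ we call $Q_n$. Then $Q_n$ is a closed topological half-strip, bounded by the line
$$\Lambda_n=\ell_n\cup\gamma([t-n-1,t-n])\cup\ell_{n+1}.$$
It lies on side $\varepsilon$ of the middle arc. The map $f:\Lambda_{n+1}\to\Lambda_n$ is a homeomorphism.

Fix $n\ge n_0$. Let $\tau$ be a crosscut of $Q_n$ from $\ell_n$ to $\ell_{n+1}$, and let $K$ be the compact part of $Q_n$ that it cuts off. If $\tau$ is far enough out, then $\tau\subset W$, and its lift $\tau'$ in $F$ joins $\ell_{n+1}$ to $\ell_{n+2}$.

The arc $\tau'$ and the compact subarc of $\Lambda_{n+1}$ between its endpoints form a Jordan curve that $f$ maps injectively onto $\partial K$. By (D), $f$ maps the closed inside $K'$ of this curve homeomorphically onto $K$. The interior of $K'$ misses $\Lambda_{n+1}$, since the interior of $K$ misses $\Lambda_n$. As $f$ preserves sides at noncritical points, $K'\subset Q_{n+1}$.

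Now let $\tau$ tend to $\infty$, so that the sets $K$ exhaust $Q_n$. By (L3), the inverses $K\to K'$ are compatible. They define a branch $g_n:Q_n\to Q_{n+1}$ of $f^{-1}$ that extends $(f|_{\Lambda_{n+1}})^{-1}$.

The maps $g_n$ and $g_{n+1}$ agree on $Q_n\cap Q_{n+1}=\ell_{n+1}$, and nonconsecutive sets $Q_n$ are disjoint. So the $g_n$ define a self-map $g$ of $\bigcup_{n\ge n_0}Q_n$. It is continuous on every finite union of the $Q_n$, and it satisfies $f\circ g=\mathrm{id}$ and $g(\gamma(s))=\gamma(s-1)$.

For any $[a,b]\subset(-\infty,t-n_0)$, some finite union of the $Q_n$ contains an $\varepsilon$-collar over $[a,b]$. The iterates of $g$ form a backward system on that collar. Hence side $\varepsilon$ is good. ∎

## 5. Both sides are good

We exclude the second alternative in Lemma 7 using expansion near infinity.

**Lemma 8.**

(a) *There is no sequence of paths $\alpha_n$ in $\{|z|>r\}$ such that $\alpha_n$ runs from $x_n$ to $x_{n+1}$, $f\circ\alpha_{n+1}=\alpha_n$, and $x_n\to\infty$.*

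(b) *Suppose $\gamma(t-n)\to\infty$ as $n\to\infty$, and let $m$ be a sufficiently large integer. Then there are a neighbourhood $\Delta$ of $\gamma(t-m)$, an open interval $I\ni t-m$ with $\gamma(I)\subset\Delta$, and branches $k_n$ of $f^{-n}$ on $\Delta$, such that $k_n\to\infty$ uniformly and $k_n(\gamma(s))=\gamma(s-n)$ for $s\in I$.*

*Proof.* Let $\mathbb H=\{\operatorname{Re}w>\log r\}$, and suppose that $w\in\mathbb H$ and $f(e^{w'})=e^w$. Since $S(f)\cup\{f(0)\}\subset D$, there is a holomorphic map $\Phi:\mathbb H\to\mathbb C$ with
$$f\circ\exp\circ\,\Phi=\exp,\qquad \Phi(w)=w'.$$
By (2), $|\Phi'|\le\frac12$. As $\mathbb H$ is convex, $\Phi$ is $\frac12$-Lipschitz.

(a) Let $d_n$ be the absolute value of the increment of a continuous logarithm along $\alpha_n$. The Lipschitz bound gives $d_{n+1}\le d_n/2$. So $\log|x_n|$ converges to a finite limit.

(b) Suppose that $|\gamma(t-n)|>er$ for all $n\ge m$. Choose logarithms $w_n$ of $\gamma(t-n)$, and maps $\Phi_n$ as above with $\Phi_n(w_n)=w_{n+1}$. Each $\Phi_n$ sends the unit disc about $w_n$ into the unit disc about $w_{n+1}$. On $\Delta=\exp(\{|w-w_m|<1\})$, put
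$$k_n=\exp\circ\,\Phi_{m+n-1}\circ\dots\circ\Phi_m\circ\log.$$
Then $|k_n|\ge|\gamma(t-m-n)|/e\to\infty$.

Let $I\ni t-m$ be an open interval with $\gamma(I)\subset\Delta$. Both $s\mapsto k_n(\gamma(s))$ and $s\mapsto\gamma(s-n)$ are lifts of $\gamma|_I$ under $f^n$. They agree at $t-m$, and the first avoids critical points. Hence they are equal. ∎

**Proposition 9.** *Both sides of $\gamma$ are good.*

*Proof.* Suppose that side $\varepsilon$ is not good. By Lemmas 4, 6 and 7, there are legs $\ell_n$ on that side, at some $t$, with $\min|\ell_n|\to\infty$. In particular $\gamma(t-n)\to\infty$. Take $m,\Delta,I,k_n$ from Lemma 8(b).

**Case 1: side $-\varepsilon$ is good.** Put $s=t-m$, choosing $m$ so large that some $(-\varepsilon)$-collar $H$ over $[s-2,s+1]$ carries a backward system $(h_n)$.

Since $k_1$ preserves sides, there is a small $(-\varepsilon)$-collar $H'\subset H\cap\Delta$, over a subinterval of $I$ around $s$, with $k_1(H')\subset H$. By (L3), on $H'$ we have
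$$h_n=k_n,\qquad h_{n+1}=h_n\circ h_1.$$
Thus $h_n\to\infty$ on $H'$. By normality, $h_n\to\infty$ locally uniformly in the interior of $H$.

Choose an interior point $x$ of $H'$, and a path $\alpha$ in the interior of $H$ from $x$ to $h_1(x)$. The path $\alpha_n=h_n\circ\alpha$ runs from $h_n(x)$ to $h_{n+1}(x)$. These paths tend to $\infty$ uniformly and satisfy $f\circ\alpha_{n+1}=\alpha_n$. This contradicts Lemma 8(a).

**Case 2: side $-\varepsilon$ is not good.** Then it also has a cut. By the density in Lemma 6, it has legs $\ell_n'$ at a parameter $t'\in I+\mathbb Z$ with $t'-t\notin\mathbb Z$. By Lemma 7, $\min|\ell_n'|\to\infty$. Also $\gamma(I-n)\to\infty$ uniformly, by Lemma 8(b).

We can therefore find $s<s'<0$ and two legs, leaving $\gamma(s)$ and $\gamma(s')$ on opposite sides, such that both legs and $\gamma([s,s'])$ avoid $\overline D$. Follow one leg until it first meets the other, possibly at $\infty$, and return along the other. Together with $\gamma([s,s'])$, this gives a Jordan curve in the sphere that avoids $\overline D$.

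By (P2), this curve separates $\gamma((-\infty,s))$ from $\gamma(0)$, and hence from $\overline D$. So for large $n$ the paths $\alpha_n(u)=\gamma(t-n-u)$, $0\le u\le1$, lie in $\{|z|>r\}$. Their endpoints tend to $\infty$, again contradicting Lemma 8(a). ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Choose $a$ so negative that collars over $[a-1,a+2]$ on both sides carry backward systems. The two systems agree on the common base. They therefore glue to branches $h_n$ of $f^{-n}$ on a thin open chart rectangle $N\supset\gamma([a,a+1])$. These branches are holomorphic. They omit $\Gamma_{a+3}$, so they form a normal family. The rest of the argument is classical.

Every limit function of $(h_n)$ is constant, possibly $\infty$. To see this, suppose that $h_{n_k}\to h$ with $h$ nonconstant. By (A),
$$\zeta=h(\gamma(a))=\lim_k\gamma(a-n_k)\in J(f).$$
By Rouché's theorem, a fixed disc $V$ about $\zeta$ lies in $h_{n_k}(N)$ for all large $k$. So $f^{n_k}(V)$ lies in the bounded set $N$. By (B), $V$ contains a repelling periodic point. The derivatives of $f^{n_k}$ at that point are unbounded, contradicting Cauchy's estimate.

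It follows that the spherical diameter of $\gamma([a-n,a-n+1])$ tends to $0$. Hence the spherical distance between $\gamma(t)$ and $f(\gamma(t))$ tends to $0$ as $t\to-\infty$. Every finite limit point of $\gamma$ at $-\infty$ is therefore fixed by $f$.

The limit set in the sphere is connected, and $f$ has only countably many fixed points. So the limit set is a single point $z_0$. Lemma 8(a) excludes $z_0=\infty$.

Since $z_0\in J(f)$, we have $|f'(z_0)|\ge1$. The local inverse $g$ of $f$ fixing $z_0$ satisfies $g(\gamma(t))=\gamma(t-1)$ for all sufficiently negative $t$. The ray contains no fixed point, so (C) gives $|f'(z_0)|>1$ or $f'(z_0)=1$. ∎

*Proof of Corollary 2.* Suppose that $\gamma$ is defined on $[T,\infty)$. Lift the arc $u\mapsto\gamma(T+1-u)$, $0\le u\le1$, under $f^p$, starting at $\gamma(T)$.

If the whole arc lifts, the lift extends $\gamma$ to $[T-1,\infty)$. The extension is injective, because any coincidence $\gamma(s)=\gamma(s')$ can be iterated forward into the original tail.

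Otherwise, by (L1), the lift tends to $\infty$, and $\gamma$ contains an asymptotic value of $f^p$. Every such value has the form $f^j(v)$, where $0\le j<p$ and $v$ is an asymptotic value of $f$. In this case $v$ escapes.

If the second case never occurs, we obtain a periodic ray, and Theorem 1 applies. Cosine maps have two critical values and no finite asymptotic values, which gives the last assertion. ∎

*Proof of Corollary 3.* Since no singular value escapes, each periodic dynamic ray is the unique, unbroken backward continuation of a periodic tail. By Corollary 2, all of them land. For this class of functions, and under the hypothesis that periodic rays land, statements 1 and 2 are Theorem C and Corollary D(3) of [BF1]. Statement 3 follows from the Main Theorem of [BF2]. Its additional hypothesis, that no singular value escapes along a periodic ray, holds here. ∎

**Remark.** Theorem 1 fails for general entire functions. The map $z\mapsto z+2+\sin z$ restricts to an increasing homeomorphism of $\mathbb R$ without fixed points. Suitably parametrised, the real axis is then an invariant ray that tends to $\infty$ at both ends.
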